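# Real zeros of Epstein zeta functions: persistence and fluctuations in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sarnak and Strömbergsson asked whether there are lattices of arbitrarily large dimension whose Epstein zeta function has no positive zero. We prove that such lattices exist in every sufficiently large dimension $n$, and that they form a proportion $n^{-3/8+o(1)}$ of all lattices of covolume one. We also prove a central limit theorem for the number of positive zeros, with explicit centering and variance. Both results come from a coupling with a continuous Gaussian analogue of the Kac polynomial, in which the dual lattice takes the place of the reciprocal polynomial.

## 1. Introduction

This paper concerns the real zeros of the Epstein zeta function
$$E_n(L,s)=\sum_{v\in L\setminus\{0\}}|v|^{-2s},\qquad \Re s>n/2,$$
where $L\subset\mathbb R^n$ is a lattice of covolume one. This function continues meromorphically, has its only pole at $s=n/2$, and satisfies $E_n(L,0)=-1$.

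Let $Z_n(L)$ be the number of its zeros in $(0,\infty)$, counted with multiplicity. They all lie in $(0,n/2)$, and $Z_n(L)=0$ exactly when $E_n(L,\cdot)$ is negative on that interval. Throughout, $L$ is chosen according to the $\mathrm{SL}_n(\mathbb R)$-invariant probability measure, and $L^*$ is its dual.

These zeros arise in energy minimization. The mean of $E_n(L,s)$ is zero for $0<s<n/2$. A lattice that minimizes $E_n(L,s)$ for every $s>0$, as $E_8$ and the Leech lattice do [2], must therefore have $Z_n(L)=0$. Sarnak and Strömbergsson [11] made this observation and asked whether lattices with $Z_n(L)=0$ exist in large dimensions.

Södergren [13] proved that the volumes determined by the short vectors of $L$ converge to a Poisson process. In [14] he found the limit law of $E_n(L,cn)$ for $1/4<c<1/2$ and deduced that $\mathbb P(Z_n=0)\to0$. Strömbergsson and Södergren later obtained Gaussian limits for lattice point counts in balls of subexponential volume [16], and a joint Poisson limit for $L$ and $L^*$ [17]. These results do not reach the central point $s=n/4$, where exponentially many vectors of both lattices contribute. To our knowledge, the existence question has remained open.

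Much more is known about Kac polynomials. Maslova [7] found the variance of the number of real roots and proved asymptotic normality. Do and Nguyen [5] extended the variance asymptotics to generalized Kac polynomials by expressing the correlations through the pseudo-hyperbolic distance. Dembo, Poonen, Shao and Zeitouni [4] showed that the probability of having no real root decays like a power of the degree. The exponent was computed by Poplavskyi and Schehr [9] and by FitzGerald, Tribe and Zaboronski [6].

### 1.1. Statement of main results

The first theorem answers the question of Sarnak and Strömbergsson.

**Theorem 1.1** (Epstein zeta functions without positive zeros). *As $n\to\infty$,*
$$\mathbb P(Z_n=0)=n^{-3/8+o(1)}.$$
*In particular, for every sufficiently large $n$ there is a lattice $L\subset \mathbb R^n$ with $E_n(L,s)<0$ for all $0<s<n/2$.*

The second describes a typical lattice.

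**Theorem 1.2** (Asymptotic normality of the number of zeros). *As $n\to\infty$,*
$$\frac{Z_n-\frac1\pi\log n}{\sqrt{\frac2\pi\left(1-\frac2\pi\right)\log n}}\xrightarrow{d}\mathcal N(0,1).$$

The proof also gives the law of the central value. Let $\omega_n$ be the volume of the unit ball.

**Corollary 1.3.** *As $n\to\infty$, $E_n(L,n/4)/\sqrt{2\omega_n\, n\log(e/2)}\xrightarrow{d}\mathcal N(0,1)$.*

*Remark 1.4.* The constants in Theorems 1.1 and 1.2 are those for the positive roots of a Kac polynomial of degree $n$. The proof produces no explicit lattice, and it does not decide whether simultaneous minimizers exist.

### 1.2. Main ideas of the proof

We adapt the scheme of Do and Nguyen [5]. They reduce to a Gaussian model, write its correlation as a function of the pseudo-hyperbolic distance, and show that the roots inside and outside the unit circle decouple. Here the half-plane $\Re s>n/4$ replaces the unit disk, and the functional equation replaces passage to the reciprocal polynomial.

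The main difficulty is that a lattice has no independent coefficients. Moreover, high moments of the normalized point counts diverge at the exponential volumes we need [16]. We therefore integrate by parts on the space of lattices, in the spirit of Meckes's use of Stein's method for Laplace eigenfunctions [8]. This requires only four moments. We obtain them, jointly for $L$ and $L^*$, from Rogers' formula, Poisson summation and the sharp Hausdorff–Young inequality. The resulting coupling fails with probability $n^{-1/2+o(1)}$, which is small enough to detect an event of probability $n^{-3/8+o(1)}$.

Section 2 states the reduction, and Section 3 proves it. Sections 4 and 5 deduce the theorems.

### 1.3. Notational conventions

Implied constants are absolute, $c$ and $C$ denote positive absolute constants, and $n$ is large. We write $L_+=L$, $L_-=L^*$, and
$$N=n\log(e/2),\qquad U=N/2-2\sqrt n,\qquad z_1=n^{-1}\log^2n,\qquad \eta=(\log n)^{-10}.$$
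For $x\in\mathbb R^n\setminus\{0\}$ put $u(x)=\log(\omega_n|x|^n)$. For an even integrable function $f$ on $\mathbb R^n$, set
$$W_L(f)=\frac1{\sqrt2}\Big(\sum_{v\in L\setminus\{0\}}f(v)-\int f\Big).$$
For a function $\phi$ on $\mathbb R$, put $\phi^\sharp(x)=e^{-u(x)/2}\phi(u(x))$ and $W_L[\phi]=W_L(\phi^\sharp)$. The map $\phi\mapsto\phi^\sharp$ preserves $L^2$ norms. We abbreviate $W_{L_\pm}$ to $W_\pm$. Expressions such as $W_L[e^{-zu}1_{u\le 0}]$ are continued meromorphically from $\Re z<1/2$. The Fourier transform has kernel $e^{-2\pi i x\cdot\xi}$.

## 2. Reduction to the Gaussian case

Write $s=n/4+nz/2$, and define
$$\mathcal E_L(z)=2^{-1/2}\omega_n^{-1/2-z}E_n(L,s),\qquad \gamma(z)=\Gamma(s)\,\Gamma(n/2+1)^{-1/2-z}.$$
The functional equation reads $\gamma(z)\mathcal E_L(z)=\gamma(-z)\mathcal E_{L^*}(-z)$. It thus suffices to study $\mathcal E_{L_+}$ and $\mathcal E_{L_-}$ on $[0,1/2)$. Put
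$$\Omega=\{|\arg z|\le\tfrac15,\ |z|\le3\}\cup\{|z|\le 2/n\},\qquad w(z)=(|z|+1/n)^{1/2}.$$
Given $a$ and independent Brownian motions $B_\pm$, define
$$G_\pm(z)=\int_a^{N/2}e^{-zu}\,dB_\pm(u)+\int_a^{N/2}e^{-z(N-u)}\,dB_\mp(u),$$
$$Y_\pm(t)=\sqrt{2z}\int_a^\infty e^{-z(u-a)}\,dB_\pm(u),\qquad z=e^{-t}.$$

**Proposition 2.1** (Gaussian model). *Let $2\le a\le4\log^2n$. One can couple $L$ with a triple $(L',B_+,B_-)$ of mutually independent variables, where $L'$ has the law of $L$, so that the following hold for both signs outside an event of probability $O((n^{-1/2}+e^{-a/4})\log^{29}n)$.*

1. *The lattices $L_\pm$ and $L'_\pm$ have equally many vectors with $u\le0$.*
2. *Uniformly for $z\in\Omega\setminus\{1/2\}$,*
$$\mathcal E_{L_\pm}(z)=W_\pm[e^{-zu}1_{u\le0}]+W_{L'_\pm}[e^{-zu}1_{(0,a]}]+G_\pm(z)+O(\eta/w(z)).$$
3. *On $\Omega$ we have $G_\pm(z)\ll (\log n)/w(z)$. If also $|z|\ge z_1$ and $z=e^{-t}$, then*
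$$G_\pm(z)=(2z)^{-1/2}e^{-az}Y_\pm(t)+O(\eta/w(z)).$$

The processes $Y_\pm$ are independent copies of a stationary Gaussian process $Y$ with covariance
$$\frac{2\sqrt{zz'}}{z+z'}=\sqrt{1-\varrho^2}=\operatorname{sech}\frac{t-t'}2,\qquad \varrho=\frac{|z-z'|}{z+z'}.$$
Here $\varrho$ is the pseudo-hyperbolic distance in the right half-plane, so this is the limiting correlator of [5] with $\tau=0$. We use two known facts about $Y$.

**Proposition 2.2.** *As $R\to\infty$:*

1. $\mathbb P(\sup_{[0,R]}Y\le0)=e^{-(3/16+o(1))R}$.
2. *The number of zeros of $Y$ in $[0,R]$ is asymptotically normal, with mean $R/(2\pi)$ and variance $(\frac1\pi(1-\frac2\pi)+o(1))R$.*

The limit in (1) exists by [4], and its value is found in [6, 9]. In (2), the Kac–Rice two-point function at distance $2v$ is $(1+f(v))/(4\pi^2)$, where
$$f(v)=\tanh^2v+\tanh v\operatorname{sech}v\arcsin(\operatorname{sech}v)-1.$$
The variance follows from $\int_0^\infty f=\pi/2-2$; see [5, §1.1]. Asymptotic normality is Cuzick's theorem [3], which applies when the covariance $r$ is smooth, $r,r''\in L^2$, and the variance is $\gg R$.

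We also need (1) at slightly shifted levels. Uniformly for $0\le R\le\log n$ and $|\beta|\le1/\log n$,
$$P_R(\beta):=\mathbb P\Big(\sup_{[0,R]}Y\le\beta\Big)=e^{-3R/16}\,n^{o(1)}.\tag{2.1}$$
To see this, represent $Y$ with $a=0$. Adding the drift $C(\log n)^{-1}u^{-1/2}1_{[1,2e^R]}\,du$ to $dB$ raises $Y$ by at least $1/\log n$ on $[0,R]$. This drift has squared $L^2$ norm $O(1/\log n)$. The Cameron–Martin formula and Hölder's inequality give $P_R(\beta+1/\log n)\ll P_R(\beta)^{1-1/\log n}$, and (2.1) follows.

## 3. Estimates for the correlations of lattice sums

### 3.1. Rogers' formula

Let $h_1,\dots,h_k$ be even Schwartz functions, with $k<n$. Let $\Lambda\subset\mathbb Z^k$ be a primitive sublattice of rank $r$, and let the rows of $(c_{ji})$ be a basis of $\Lambda$. Put
$$I(\Lambda)=\int_{(\mathbb R^n)^r}\prod_{i=1}^k h_i\Big(\sum_{j=1}^r c_{ji}y_j\Big)\,dy.$$
Rogers' formula [10], indexed by sublattices, states that $\mathbb E\prod_i\sum_{v\in L\setminus\{0\}}h_i(v)$ is the sum of $I(\Lambda)$ over all $\Lambda$ whose basis matrix has no zero column. The sum converges absolutely [12]. The formula also holds for nonnegative Borel functions.

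If $\Lambda$ contains the $i$th standard basis vector, then $\int h_i$ factors out of $I(\Lambda)$. Centering removes exactly these terms. Hence
$$\mathbb E\prod_{i=1}^kW_L(h_i)=2^{-k/2}\sum_{\Lambda\text{ admissible}}I(\Lambda),\tag{3.1}$$
where *admissible* means that there is no zero column and that $\Lambda$ contains no standard basis vector. For real even $f,g\in L^1\cap L^2$, the case $k=2$ gives
$$\mathbb E\,W_L(f)W_L(g)=\sum_{\substack{j,k\ge1\\(j,k)=1}}\int f(jy)g(ky)\,dy=\langle f,g\rangle+O(2^{-n/2}\|f\|_2\|g\|_2).\tag{3.2}$$

### 3.2. Asymptotic independence of a lattice and its dual

We use Beckner's inequality [1]: for $1<p\le2$,
$$\|\widehat f\|_{p'}\le\big(p^{1/p}/p'^{\,1/p'}\big)^{n/2}\|f\|_p.\tag{3.3}$$
For $p=4/3$ the constant is $(16/27)^{n/8}$.

**Lemma 3.1.** *Let $f_1,\dots,f_4$ be real, even, smooth functions supported in the ball $\{u\le N/2-\sqrt n\}$, with $\|f_i\|_2,\|f_i\|_\infty\le1$. Let $\sigma_i$ be signs, and put $C_{ij}=1_{\sigma_i=\sigma_j}\langle f_i,f_j\rangle$. Then, up to errors $O(e^{-n^{1/6}})$,*
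$$\mathbb E\,W_{\sigma_1}(f_1)W_{\sigma_2}(f_2)=C_{12},$$
$$\mathbb E\prod_{i=1}^4W_{\sigma_i}(f_i)=C_{12}C_{34}+C_{13}C_{24}+C_{14}C_{23}+2\cdot1_{\sigma_1=\dots=\sigma_4}\int f_1f_2f_3f_4.$$

*Proof.* Poisson summation gives $W_{L^*}(f)=W_L(\widehat f)$. We may therefore use (3.1), with $h_i=f_i$ if $\sigma_i=+$ and $h_i=\widehat f_i$ otherwise.

Take $1/p=1/2+\epsilon$ with $\epsilon=n^{-1/3}$. The constant in (3.3) is then $\exp(-\epsilon N+O(n\epsilon^3))$. Hölder's inequality gives $\|f_i\|_p\le e^{\epsilon(N/2-\sqrt n)}$. Thus
$$|\langle f_i,\widehat f_j\rangle|\le\|f_i\|_p\|\widehat f_j\|_{p'}\ll e^{-2n^{1/6}}.$$
It follows that $\langle h_i,h_j\rangle=C_{ij}+O(e^{-2n^{1/6}})$, and (3.2) proves the first claim. Taking $p=4/3$ instead gives
$$\|\widehat f_i\|_4\le(8e/27)^{n/8}\le e^{-cn},\qquad\text{while}\quad \|f_i\|_4\le1.\tag{3.4}$$
We now go through the admissible $\Lambda\subset\mathbb Z^4$, calling a contribution negligible if it is $O(e^{-cn})$.

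*Rank one.* Here $\Lambda$ is generated by a primitive vector $(k_1,\dots,k_4)$ with no zero entry, and
$$|I(\Lambda)|\le\prod_i|k_i|^{-n/4}\|h_i\|_4.$$
The terms with some $|k_i|\ge2$ have negligible sum. Each of the other eight equals $\int h_1h_2h_3h_4$. By (3.4), this is negligible unless all signs are $+$.

*Rank three.* Here $\Lambda$ is the orthogonal complement in $\mathbb Z^4$ of such a vector. A primitive sublattice and its orthogonal complement have the same covolume, so Fourier inversion gives $I(\Lambda)=\int\prod_i\widehat h_i(k_i\xi)\,d\xi$. As before, the total is negligible apart from a term $8\int f_1f_2f_3f_4$ when all signs are $-$.

*Rank two.* Let $\Delta_{ij}$ be the $2\times2$ minors of the basis matrix; they determine $\Lambda$. By admissibility, no three columns are parallel.

Suppose first that no two columns are parallel. Let $q$ be the largest of $|\Delta_{12}\Delta_{34}|$, $|\Delta_{13}\Delta_{24}|$ and $|\Delta_{14}\Delta_{23}|$. The Plücker relation forces $q\ge2$, and Cauchy–Schwarz gives $|I(\Lambda)|\le q^{-n/2}$. At most $(2q)^6$ lattices have a given $q$, so the sum is negligible.

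Suppose next that two columns are parallel, say the first two. After a change of basis the columns are $(k_1,0)$, $(k_2,0)$, $(l_3,k_3)$, $(l_4,k_4)$, with all $k_i\ne0$. The $k_i$ and $\Delta=\Delta_{34}$ determine $\Lambda$. Parseval's identity in the second variable gives
$$I(\Lambda)=\int P_1(x)\widehat P_2(\Delta x)\,dx,$$
where
$$P_1(x)=h_1(k_1x)h_2(k_2x),\qquad P_2(x)=\widehat h_3(k_4x)\widehat h_4(k_3x).$$
Put $K=|k_1k_2k_3k_4|$. If $\Delta\ne0$, then
$$|I(\Lambda)|\le|\Delta|^{-n/2}K^{-n/4}\|h_1\|_4\|h_2\|_4\|\widehat h_3\|_4\|\widehat h_4\|_4.$$
By (3.4), these terms have negligible sum unless the signs are $(+,+,-,-)$. For those signs, (3.3) gives
$$|I(\Lambda)|\le(16/27)^{n/8}|\Delta|^{-n/4}\|P_1\|_{4/3}\|P_2\|_{4/3}\le(16/27)^{n/8}|\Delta|^{-n/4}K^{-3n/8},$$
and the sum is again negligible.

If $\Delta=0$, then $|I(\Lambda)|\le K^{-n/2}$, so only $K=1$ matters. This leaves four lattices, each contributing $\langle h_1,h_2\rangle\langle h_3,h_4\rangle$. Summing over the three pairings and including the factor $1/4$ in (3.1) completes the proof. ∎

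### 3.3. Integration by parts

**Lemma 3.2.** *Let $a\ge2$, and let $\phi\in C_c^\infty(a,U)$ be real with $\|\phi\|_2\le1$. Let $\phi_1,\dots,\phi_m\in C_c^\infty(-\infty,U)$ be real, and put $\chi_j=\phi_j/2-\phi_j'$. Assume that $\|\chi_j\|_2\le K$ and $\|\chi_j^\sharp\|_\infty\le n^2$, where $1\le K\le n^2$. For signs $\sigma,\sigma_j$, let $F=(W_{\sigma_j}[\phi_j])_{j\le m}$. If $\Psi\in C^1(\mathbb R^m)$ and its partial derivatives are bounded by $1$, then*
$$\mathbb E\big[W_\sigma[\phi]\Psi(F)\big]=\sum_{j}1_{\sigma_j=\sigma}\langle\phi,\phi_j\rangle\,\mathbb E\,\partial_j\Psi(F)+O\big(mK(n^{-1}+e^{-a/2})\big).$$

*Proof.* Let $A$ run over an orthonormal basis, for the trace form, of the traceless symmetric matrices. This space has dimension $d=(n-1)(n+2)/2$. Put
$$\theta=1-\frac1n,\qquad q_A(x)=\frac{\langle Ax,x\rangle}{|x|^2},\qquad \partial_AH(L)=\frac1n\frac{d}{dt}H(e^{tA}L)\Big|_{t=0}.$$
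By invariance of the measure, $\mathbb E\,\partial_AH=0$ whenever $H$ is $C^1$ and both $H$ and $\partial_AH$ are integrable.

We have $\sum_Aq_A^2=\theta$ and $\sum_AA^2=(d/n)I$. The spherical average of $q_Aq_{A'}$ is $(\theta/d)1_{A=A'}$. For a vector $v\in L$,
$$\partial_Au(v)=q_A(v),\qquad \sum_A\partial_Aq_A(v)=\frac2n\Big(\frac dn-\theta\Big)=\theta.$$
Vectors of $L^*$ move by $e^{-tA}$, which reverses both signs. Hence, for $\psi\in C_c^\infty(\mathbb R)$,
$$\sum_A\partial_AW_\sigma(\psi^\sharp q_A)=\sigma\theta\,W_\sigma[\psi'+\psi/2],\qquad \partial_AW_{\sigma_j}[\phi_j]=-\sigma_jW_{\sigma_j}(\chi_j^\sharp q_A).\tag{3.5}$$
Here we used that $(\psi'+\psi/2)^\sharp$ and $\chi_j^\sharp q_A$ have integral zero.

Now take
$$\psi(u)=\kappa(u)\int_{-\infty}^ue^{-(u-v)/2}\phi(v)\,dv,$$
where $\kappa$ decreases smoothly from $1$ to $0$ on $[U+\sqrt n-1,U+\sqrt n]$. Then $\psi$ is supported in $[a,N/2-\sqrt n]$, with $\|\psi\|_2\le2$ and $\|\psi\|_\infty\le1$. The function $\psi'+\psi/2-\phi$ vanishes on $(-\infty,U]$ and has $L^2$ norm $O(e^{-\sqrt n/2})$. By (3.2), (3.5) and integration by parts,
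$$\mathbb E\big[W_\sigma[\phi]\Psi(F)\big]=\sum_j\mathbb E[\tau_j\,\partial_j\Psi(F)]+O(e^{-\sqrt n/2}),$$
where
$$\tau_j=\frac{\sigma\sigma_j}{\theta}\sum_AW_\sigma(\psi^\sharp q_A)\,W_{\sigma_j}(\chi_j^\sharp q_A).$$
Apply Lemma 3.1, after rescaling the functions by powers of $n$. Up to errors $n^{O(1)}e^{-n^{1/6}}$, it gives
$$\mathbb E\tau_j=1_{\sigma_j=\sigma}\langle\psi,\chi_j\rangle=1_{\sigma_j=\sigma}\langle\phi,\phi_j\rangle$$
and
$$\operatorname{Var}\tau_j\le\frac2d\|\psi\|_2^2\|\chi_j\|_2^2+2\int e^{-u}\psi^2\chi_j^2\,du\ll K^2(n^{-2}+e^{-a}).$$
Replacing each $\tau_j$ by its mean proves the lemma. ∎

### 3.4. Coupling with Brownian motion

For $b\ge2$, call $\phi$ *$b$-tame* if it is holomorphic on the triangle
$$\mathcal D_b=\{u:\ |\Im u|\le2(1+\Re u),\ \Re u\le5b/4\}$$
and satisfies $|\phi(u)|\le(2+\Re u)^{-1/2}$ there. If $|\arg z|\le1/5$ and $u\in\mathcal D_U$, then
$$\Re(zu)\ge\tfrac12(\Re u-1)\Re z,\qquad \Re(z(N-u))\ge\tfrac1{16}N\,\Re z.\tag{3.6}$$
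Consequently, for $z\in\Omega$, the functions $cw(z)e^{-zu}$ and $cw(z)e^{-z(N-u)}$ are $U$-tame. For $b\le U$, the function $cb^{-1/2}e^{-zu}$ is $b$-tame.

A *block* is either $(0,1]$ or an interval $(y,y']$ with $y\ge1$ and $\sqrt2\le y'/y\le2$. The interval $(0,b]$ is a disjoint union of $O(\log b)$ blocks, and so is $(a,b]$ when $2\le a\le b/2$. Let $p_{J,k}$, $k\ge0$, be the orthonormal Legendre polynomials of a block $J$, extended by zero.

If $J\subset(0,b]$, a $b$-tame $\phi$ is $O(|J|^{-1/2})$ on the disk of radius $|J|$ about the midpoint of $J$. Since $p_{J,k}$ is orthogonal to polynomials of degree less than $k$, Taylor's theorem gives
$$\langle\phi,p_{J,k}\rangle\ll2^{-k}.\tag{3.7}$$
The Legendre series therefore converges in $C^1(\overline J)$. Both $W_L$ and Brownian integration can be applied to it termwise, for all tame $\phi$ at once. In particular, if $I$ is $(0,b]$ or $(a,b]$, then (3.2) gives
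$$\mathbb E\sup_{\phi\ b\text{-tame}}|W_L[\phi1_I]|^2\ll\log^2b.\tag{3.8}$$

**Lemma 3.3.** *Let $2\le a\le b/2$, $b\le U$ and $0<\delta<1$. Put $\epsilon=n^{-1/2}+e^{-a/4}$ and $\ell=\log(b/\epsilon)$. One can couple $L$ with a triple $(L',B_+,B_-)$ as in Proposition 2.1 so that the following hold outside an event of probability $O(\delta^{-2}\ell^9\epsilon)$. Part (1) of that proposition is valid, and for all $b$-tame $\phi$,*
$$\big|W_\pm[\phi1_{(0,a]}]-W_{L'_\pm}[\phi1_{(0,a]}]\big|\le\delta,\qquad \Big|W_\pm[\phi1_{(a,b]}]-\int_a^b\phi\,dB_\pm\Big|\le\delta.$$

*Proof.* Split $(0,a]$ and $(a,b]$ into blocks, and let $D=\lceil\log_2(1/\epsilon)\rceil$. Define three random vectors.

- $\mathbf S$ consists of $W_\pm[e^{u/2}1_{u\le0}]$ and of $W_\pm[p_{J,k}]$ for $J\subset(0,a]$ and $k\le D$.
- $\mathbf F$ consists of $W_\pm[p_{J,k}]$ for $J\subset(a,b]$ and $k\le D$.
- $\mathbf G$ consists of the integrals $\int p_{J,k}\,dB_\pm$ corresponding to $\mathbf F$, with $B_\pm$ independent of $L$ for now.

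There are $m\ll\ell^2$ coordinates. We claim that
$$|\mathbb E\Phi(\mathbf S,\mathbf F)-\mathbb E\Phi(\mathbf S,\mathbf G)|\ll m^2D^3\epsilon\tag{3.9}$$
whenever $\Phi$ is smooth with first and second partial derivatives bounded by $1$.

Multiply each test function by a smooth cutoff supported inside its interval, with transitions of width $\epsilon^2/10$. For $e^{u/2}1_{u\le0}$, place the left transition at $2\log\epsilon$. On $J$ we have $p_{J,k}\ll D^{1/2}$ and $p_{J,k}'\ll D^{5/2}$. Each function thus changes by $O(D^{1/2}\epsilon)$ in $L^2$, which is acceptable in (3.9). The smoothed functions satisfy the hypotheses of Lemma 3.2 with $K\ll D^3/\epsilon$.

For the smoothed vectors, put $g(t)=\mathbb E\Phi(\mathbf S,\mathbf F\cos t+\mathbf G\sin t)$. Then
$$g'(t)=\sum_i\mathbb E\big[(\mathbf G_i\cos t-\mathbf F_i\sin t)\,\partial_i\Phi\big].$$
Apply Gaussian integration by parts to $\mathbf G_i$, and Lemma 3.2 to $\mathbf F_i$ with $\mathbf G$ fixed. The test functions of $\mathbf S$ are orthogonal to those of $\mathbf F$, so the main terms cancel. Hence $g'(t)\ll m^2K\epsilon^2$, and integration over $[0,\pi/2]$ proves (3.9).

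Let $\delta'=c\delta/\ell$. Mollifying indicator functions in (3.9) gives, for every closed set $H$,
$$\mathbb P((\mathbf S,\mathbf F)\in H)\le\mathbb P\big(\operatorname{dist}_\infty((\mathbf S,\mathbf G),H)\le\delta'\big)+O(\delta^{-2}\ell^9\epsilon).$$
By Strassen's theorem [15], the two laws have a coupling under which the vectors are within $\delta'$, except with probability $O(\delta^{-2}\ell^9\epsilon)$. Use conditional distributions to extend the first vector to $L$ and the second to $(L',B_+,B_-)$.

The number $1+\sqrt2\,W_L[e^{u/2}1_{u\le0}]$ counts the nonzero vectors with $u\le0$. It is an integer, so part (1) follows.

For the other assertions, expand $\phi$ and use (3.7). The terms with $k\le D$ contribute $O(\ell\delta')\le\delta/2$. The supremum over $\phi$ of the remaining terms has expectation $O(\ell2^{-D})=O(\ell\epsilon)$. Markov's inequality completes the proof. ∎

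### 3.5. Proof of Proposition 2.1

We first show that, outside an event of probability $O(n^{-1/2}\log^{22}n)$, uniformly on $\Omega\setminus\{1/2\}$,
$$\mathcal E_L(z)=W_L[e^{-zu}1_{u\le U}]+W_{L^*}[e^{-z(N-u)}1_{(a,U]}]+O(\eta/w(z)).\tag{3.10}$$
By (3.8), we may assume that
$$|W_{L^*}[\phi1_{(a,U]}]|\le n^{2/3}\quad\text{for all $U$-tame }\phi.\tag{3.11}$$

*The range $|z|\ge z_1$.* Let $\mathcal R(y)=2^{-1/2}(\#\{v\in L\setminus\{0\}:u(v)\le y\}-e^y)$. By (3.2), $\mathbb E|\mathcal R(y)|\ll e^{y/2}$. For $\Re z>1/2$, partial summation gives
$$\mathcal E_L(z)-W_L[e^{-zu}1_{u\le U}]=-e^{-(1/2+z)U}\mathcal R(U)+(\tfrac12+z)\int_U^\infty e^{-(1/2+z)y}\mathcal R(y)\,dy.$$
Almost surely the integral converges throughout $\Re z>0$, so the identity holds there. The supremum of the right side over our range has expectation $O(ne^{-c\log^2n})$. Also, $n^2e^{-z(N-u)}$ is $U$-tame by (3.6), so the dual term in (3.10) is at most $1/n$ in modulus. This proves (3.10) in this range.

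*The range $|z|\le z_1$.* Put $Q_z(u)=\Gamma(s,y(u))/\Gamma(s)$, where $\Gamma(s,y)$ is the upper incomplete gamma function and
$$y(u)=\big(\Gamma(n/2+1)e^u\big)^{2/n}=\frac n4\exp\Big(\frac2n\big(u-N/2+O(\log n)\big)\Big).$$
Thus $y(u(x))=\pi|x|^2$. Splitting the Mellin transform of the theta function of $L$ at $1$ gives the classical identity
$$\mathcal E_L(z)=W_L[e^{-zu}Q_z]+\frac{\gamma(-z)}{\gamma(z)}W_{L^*}[e^{zu}Q_{-z}],\qquad |\Re z|<\tfrac12.\tag{3.12}$$
For $|z|\le2z_1$, Stirling's formula gives
$$\gamma(-z)/\gamma(z)=e^{-zN}\big(1+O(n^{-1}\log^3n)\big).\tag{3.13}$$
With $k=\sqrt n/2$, the defining integrals show that
$$|Q_z|\le y^{-k}\frac{\Gamma(\Re s+k)}{|\Gamma(s)|},\qquad |1-Q_z|\le y^{k}\frac{\Gamma(\Re s-k)}{|\Gamma(s)|}.$$
The two gamma ratios are $O((n/4)^{\pm k})$. Hence $|Q_z(u)-1_{u\le U}|\ll e^{-|u-N/2|/\sqrt n}$.

By (3.2), each of the holomorphic functions
$$W_\pm\big[e^{-z(u-N/2)}(Q_z-1_{u\le U})\big],\qquad W_{L^*}\big[e^{zu}1_{(-\log n,a]}\big]$$
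now has second moment $O(\sqrt n)$ on $|z|\le2z_1$. By the mean value property, so does its supremum on $|z|\le z_1$. These suprema are therefore at most $\eta\sqrt n/\log n\ll\eta/w(z)$, except with probability $O(n^{-1/2}\log^{22}n)$.

The expected number of nonzero vectors of $L^*$ with $u\le-\log n$ is $1/n$. When there are none, $W_{L^*}[e^{zu}1_{u\le-\log n}]=O(1)$. Insert these bounds into (3.12), and use $e^{-zN/2}\ll1$ on $\Omega$. The error from (3.13) is controlled by (3.11). This proves (3.10).

The same formula holds with $L$ and $L^*$ exchanged. Apply Lemma 3.3 with $b=U$ and $\delta=\eta$. It gives parts (1) and (2), except that the integrals in $G_\pm$ end at $U$ instead of $N/2$.

Finally, outside an event of probability $O(1/n)$,
$$|B_\pm(u)-B_\pm(v)|\le(1+|u-v|)^{1/2}\log(n+u+v)\qquad(u,v\ge0).$$
Integration by parts then bounds the missing integrals over $[U,N/2]$ by $O(|e^{-zU}|n^{1/4}\log n)=O(\eta/w(z))$. It also gives $G_\pm\ll(\log n)/w$. For $|z|\ge z_1$, it shows that $G_\pm(z)$ differs from $\int_a^\infty e^{-zu}dB_\pm$ by $O(n^2e^{-c\log^2n})$. This proves parts (2) and (3). ∎

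## 4. Proof of Theorem 1.1

The short vectors are not Gaussian, so we first show that they are favorable with reasonable probability. Let $\mathcal A(a,h)$ be the event that neither $L$ nor $L^*$ has a nonzero vector with $u\le0$, and that
$$W_\pm[e^{-zu}1_{(0,a]}]\le h\qquad\text{for all }0\le z\le\tfrac12.$$

**Lemma 4.1.** *For large $n$ there is $a\in[2\log n,4\log^2n]$ with $\mathbb P(\mathcal A(a,1))\ge a^{-5}$.*

*Proof.* Strömbergsson and Södergren [17] proved the following. The volumes $\omega_n|v|^n$, taken over pairs $\pm v$ in $L$ and in $L^*$ respectively, converge jointly to two independent Poisson processes of intensity $1/2$ on the positive half-line.

For one such process, the analogue of $W_L[1_{(0,y]}]$ is a martingale $M(y)$ with $\mathbb EM(y)^2=y$. Let $p=\mathbb P(\sup_{y\le a}M(y)\le1/4)$. Stopping $M$ when it first exceeds $1/4$ gives $(1-p)/4\le\sqrt{ap}$, so $p\gg1/a$. On this event, partial summation gives $\int_0^ae^{-zu}dM\le1/4$ for all $z\ge0$. Independently, the process has no point in $(0,1]$ with probability $e^{-1/2}$. Thus, for each large fixed $a_0$ and all sufficiently large $n$,
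$$\mathbb P(\mathcal A(a_0,1/2))\ge a_0^{-5}.$$

Suppose now that $a_0\le a<2\log n$. Apply Lemma 3.3 with $b=a^2$ and $\delta=a^{-3}$. With probability $\gg a^{-4}$, both $B_\pm(u)-B_\pm(a)$ stay below $1/a$ on $[a,a^2]$. This event is independent of $L'$, and it implies $\int_a^{a^2}e^{-zu}dB_\pm\le1/a$ for all $z\ge0$. Since $ca^{-1}e^{-zu}$ is $b$-tame,
$$\mathbb P(\mathcal A(a^2,h+2/a))\ge ca^{-4}\,\mathbb P(\mathcal A(a,h))-O(a^{15}e^{-a/4}).$$
If $a_0$ is large, the lower bound $a^{-5}$ therefore passes from $a$ to $a^2$. Iterate until $a\ge2\log n$. The increments of $h$ sum to less than $1/2$. ∎

**The lower bound.** Take $a$ from Lemma 4.1 and use Proposition 2.1. Its exceptional event has probability at most $n^{-1/2+o(1)}$. Let $\mathcal B$ be the event that
$$G_+(z)\le-\frac{\sqrt{\operatorname{Var}G_+(z)}}{\log n}\qquad\text{for all real }|z|\le\tfrac12.$$
Since $G_-(z)=e^{-zN}G_+(-z)$, the same inequality then holds for $G_-$.

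As a process, $G_+(z)$ has the law of $e^{-az}\int_0^{N'}e^{-zu}dB$, where $N'=N-2a$. All its correlations are positive. For $z,z'>0$ the correlation is
$$\frac{2\sqrt{zz'}}{z+z'}\cdot\frac{1-e^{-(z+z')N'}}{\sqrt{(1-e^{-2zN'})(1-e^{-2z'N'})}}\ \ge\ \frac{2\sqrt{zz'}}{z+z'}.$$
Split $[-1/2,1/2]$ at $\pm1/N'$. By Brownian scaling, the constraint on the middle interval has probability bounded below. Slepian's inequality and (2.1) give
$$\mathbb P(\mathcal B)\gg P_{\log(N'/2)}(-1/\log n)^2=n^{-3/8+o(1)}.$$

Suppose that $\mathcal B$ occurs, that $L'\in\mathcal A(a,1)$, and that the coupling succeeds. Then $L_\pm$ have no nonzero vectors with $u\le0$. For $0\le z<1/2$ we get
$$W_\pm[e^{-zu}1_{u\le0}]=-\frac{1}{\sqrt2\,(1/2-z)}\le-\sqrt2,$$
and hence
$$\mathcal E_{L_\pm}(z)\le1-\sqrt2+G_\pm(z)+O(\eta/w(z)).$$
If $z\le1/a$, then $G_\pm(z)\le-c/(w(z)\log n)$, which dominates the error. If $z>1/a$, then $G_\pm(z)\le0$ and the error is $O(\eta\sqrt a)=o(1)$. In both cases $\mathcal E_{L_\pm}(z)<0$, so $Z_n(L)=0$. Since $L'$ is independent of $\mathcal B$,
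$$\mathbb P(Z_n=0)\ge a^{-5}n^{-3/8+o(1)}-n^{-1/2+o(1)}=n^{-3/8+o(1)}.$$

**The upper bound.** Use Proposition 2.1 with $a=2\log n$, and put
$$\lambda=3+\max_\pm\sup_{0\le z\le1/2}\big|W_{L'_\pm}[e^{-zu}1_{(0,a]}]\big|.$$
This variable is independent of $Y_\pm$, and $\mathbb E\lambda^2\ll a\log^2a$ by (3.8). For $0\le z\le1/4$ we always have $W_\pm[e^{-zu}1_{u\le0}]\ge-3$.

If $Z_n(L)=0$ and the coupling succeeds, it follows that
$$Y_\pm(t)\le C(\lambda\sqrt z+\eta)\le\frac1{\log n}\qquad\text{whenever } z_1\le z=e^{-t}\le\eta^2/\lambda^2.$$
Conditionally on $L'$, estimate (2.1) bounds the probability of these two independent constraints by $(\lambda^2z_1/\eta^2)^{3/8}n^{o(1)}$. This bound is trivially valid if the interval is empty. Therefore
$$\mathbb P(Z_n=0)\le n^{-3/8+o(1)}\,\mathbb E\lambda^{3/4}+n^{-1/2+o(1)}=n^{-3/8+o(1)}.\qquad∎$$

## 5. Proof of Theorem 1.2 and Corollary 1.3

Put $T=\log n$, and use Proposition 2.1 with $a=200\log T$. The coupling succeeds with probability $1-o(1)$. On $\Omega$,
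$$(z-\tfrac12)W_L[e^{-zu}1_{u\le0}]\ll1+\sum_{u(v)\le0}e^{-7u(v)/2}.$$
The right side is bounded in probability, because the expected number of nonzero vectors with $u\le y$ is $e^y$. Together with (3.8), this shows that with probability $1-o(1)$,
$$(z-\tfrac12)\big(\mathcal E_{L_\pm}(z)-G_\pm(z)\big)\ll\log T+\eta/w(z)\qquad(z\in\Omega).\tag{5.1}$$
Since $G_+(0)$ is centered Gaussian with variance $N-2a$, the case $z=0$ proves Corollary 1.3.

*The core region.* Write $z=e^{-t}$, and let $I=[20\log T,\,T-3\log T]$. By (5.1) and Proposition 2.1(3),
$$\sqrt{2z}\,e^{az}\mathcal E_{L_\pm}(z)=Y_\pm(t)+O(T^{-9})$$
for complex $t$ within distance $1/5$ of $I$. By Cauchy's estimate, the same approximation holds in $C^1(I)$.

We claim that $|Y|+|Y'|\ge T^{-3}$ on $I$ with probability $1-o(1)$. We may assume that $|Y'|+|Y''|\le T$ on $[0,T]$. A failure of the claim then forces $|Y|+|Y'|\le2T^{-3}$ on an interval of length $T^{-4}$. The set of such points in $[0,T]$ has expected measure $O(T^{-5})$, so Markov's inequality proves the claim.

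On each component of $\{t\in I:|Y_\pm(t)|<T^{-3}/2\}$, both functions in the approximation thus have nonvanishing derivative. Each has exactly one zero there, unless the component reaches an endpoint of $I$. Neither vanishes elsewhere in $I$. Their zero counts on $I$ therefore differ by at most $2$.

*The remaining zeros.* Suppose that $H$ is holomorphic and bounded by $M$ on the rectangle $|\Re t-t_0|<r+1$, $|\Im t|<1/5$. By Harnack's inequality, the Green function of this rectangle with pole $t_0$ is at least $e^{-C(r+1)}$ on $[t_0-r,t_0+r]$. By the Poisson–Jensen formula, $H$ has at most
$$e^{C(r+1)}\log\big(M/|H(t_0)|\big)$$
zeros on that segment. Choose $r=c\log T$ so that the first factor is $O(T^{1/4})$.

Apply this to $H(t)=(z-\frac12)(z+1/n)^{1/2}\mathcal E_{L_\pm}(z)$. By (5.1) and Proposition 2.1(3), we may take $M=T^2$. The set $[0,T]\setminus I$ is covered by $O(1)$ segments with centers $t_0\in[r,T]$.

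At each center, (5.1) shows that $H(t_0)$ is a Gaussian variable of variance $\asymp1$ plus $o(1)$. Hence $|H(t_0)|\ge1/T$ at all centers with probability $1-o(1)$. These segments then contain $O(T^{1/4}\log T)$ zeros. In the same way, Jensen's formula for $n^{-1/2}\mathcal E_{L_\pm}$ on $|z|\le2/n$ gives $O(\log T)$ zeros with $0\le z\le1/n$.

With probability $1-o(1)$, we conclude that
$$Z_n(L)=\#\{t\in I:Y_+(t)=0\}+\#\{t\in I:Y_-(t)=0\}+O(T^{1/4}\log T).$$
The two counts are independent, and $|I|=T+O(\log T)$. Proposition 2.2(2) now proves Theorem 1.2. ∎

## References

1. W. Beckner, *Inequalities in Fourier analysis*, Ann. of Math. 102 (1975).
2. H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska, *Universal optimality of the $E_8$ and Leech lattices and interpolation formulas*, Ann. of Math. 196 (2022).
3. J. Cuzick, *A central limit theorem for the number of zeros of a stationary Gaussian process*, Ann. Probab. 4 (1976).
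4. A. Dembo, B. Poonen, Q.-M. Shao and O. Zeitouni, *Random polynomials having few or no real zeros*, J. Amer. Math. Soc. 15 (2002).
5. Y. Q. Do and N. D. V. Nguyen, *Real roots of random polynomials: asymptotics of the variance*, arXiv:2303.05478.
6. W. FitzGerald, R. Tribe and O. Zaboronski, *Asymptotic expansions for a class of Fredholm Pfaffians and interacting particle systems*, Ann. Probab. 50 (2022).
7. N. B. Maslova, *On the variance of the number of real roots of random polynomials* and *On the distribution of the number of real roots of random polynomials*, Theory Probab. Appl. 19 (1974).
8. E. Meckes, *On the approximate normality of eigenfunctions of the Laplacian*, Trans. Amer. Math. Soc. 361 (2009).
9. M. Poplavskyi and G. Schehr, *Exact persistence exponent for the 2D-diffusion equation and related Kac polynomials*, Phys. Rev. Lett. 121 (2018).
10. C. A. Rogers, *Mean values over the space of lattices*, Acta Math. 94 (1955).
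11. P. Sarnak and A. Strömbergsson, *Minima of Epstein's zeta function and heights of flat tori*, Invent. Math. 165 (2006).
12. W. M. Schmidt, *On the convergence of mean values over lattices*, Canad. J. Math. 10 (1958).
13. A. Södergren, *On the Poisson distribution of lengths of lattice vectors in a random lattice*, Math. Z. 269 (2011).
14. A. Södergren, *On the value distribution of the Epstein zeta function in the critical strip*, Duke Math. J. 162 (2013).
15. V. Strassen, *The existence of probability measures with given marginals*, Ann. Math. Statist. 36 (1965).
16. A. Strömbergsson and A. Södergren, *On the generalized circle problem for a random lattice in large dimension*, Adv. Math. 345 (2019).
17. A. Strömbergsson and A. Södergren, *On a mean value formula for multiple sums over a lattice and its dual*, arXiv preprint (2022).
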